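\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\lcm}{lcm}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\G{{\mathbb G}}
\def\A{{\mathbb A}}
\def\P{{\mathbf P}}
\def\X{{\mathbf X}}
\def\Y{{\mathbf Y}}
\def\go{\mathfrak{o}}
\def\cA{{\mathcal A}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cW{{\mathcal W}}
\def\hG{\widehat{\Gamma}}

\begin{document}

\title[Finiteness of integral Brauer-Manin sets]
{Finiteness of integral Brauer-Manin sets and Harari-Voloch's conjecture over number fields}
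\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field and $S$ a finite set of places containing the
Archimedean ones. We show that the $S$-integral Brauer-Manin set of a
punctured projective line is finite as soon as the number of rational
punctures exceeds a bound depending only on $[F:\Q]$. We prove the
conjecture of Harari and Voloch, for all $F$ and $S$, for the complement in
$\P^1_{\go_S}$ of sufficiently many sections of moderate height. Both
results come from a local form of Skolem's conjecture: over an abelian
number field, every non-degenerate solution of a system of purely
exponential equations is isolated among the adelic solutions.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Harari and Voloch \cite{HV} conjectured that the Brauer-Manin conditions cut
out exactly the $S$-integral points of a hyperbolic rational curve. This is
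a case of Skolem's conjecture \cite{Sk} that a system of purely exponential
equations is solvable if it is solvable to every modulus, and it is the
affine counterpart of Stoll's conjectures \cite{St} on projective curves.
Over global function fields it was proved by Liu and Xu \cite{LX} with the
help of a theorem of Sun \cite{Sun}; see \cite{PV}, \cite{CV} for projective
curves. Over number fields much less is known. Liu and Xu treat $F=\Q$,
$S=\{\infty\}$ when the boundary has two closed points, a situation where
the relevant group of units is finite. Cases of Skolem's conjecture in
multiplicative rank one are due to Schinzel \cite{Sc} and to Bartolome, Bilu
and Luca \cite{BBL}. The purpose of this paper is to deal with arbitrary
number fields and arbitrary $S$, hence with unit groups of any rank.

We first fix some notation. Let $F$ be a number field with ring of integers
$\go_F$. The letter $S$ always denotes a finite set of places containing the
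Archimedean ones, $\go_S$ is the ring of $S$-integers and $\A_F^S$ is the
ring of adeles off $S$. For a finite place $v$, let $\go_v$ be the ring of
integers of $F_v$ and $k_v$ its residue field. For a torus $T$ over $F$, the
closure of $T(F)$ in $T(\A_F^S)$ is written $\overline{T(F)}^S$. For a
variety $X$ over $F$, put
$$B_S(X)=\Ker\Big[\Br(X)\to\prod_{v\in S}\Br(X_{F_v})\Big]$$
and let $X(\A_F^S)^{B_S(X)}$ be the set of adelic points orthogonal to this
group. (In \cite{LX} the constant classes are added to $B_S(X)$. They impose
no further condition.) Let $X=\P^1_F\setminus D$ with $D$ reduced of degree
at least $3$, and let $\X$ be an integral model of $X$ over $\go_S$. The
conjecture of Harari and Voloch (\cite{HV}, Conjecture 2) says that
\begin{equation}\label{HV}
\X(\go_S)=\Big(\prod_{v\notin S}\X(\go_v)\Big)^{B_S(X)}.
\end{equation}
The left-hand side is finite by Siegel's theorem. The right-hand side is a
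priori only compact.

\begin{definition}\label{nondeg}
A constructible subset of a split torus is \emph{non-degenerate} if it does
not contain the generic point of any subtorus of positive dimension.
\end{definition}

Our first result shows that Skolem's conjecture holds in a neighborhood of
every non-degenerate solution, whatever the number of terms and of unknowns.

\begin{thm}{\rm (Corollary \ref{isolated})}
Let $K$ be a finite abelian extension of $\Q$, let $X$ be a closed
subvariety of a split torus $T$ over $K$, and put
$\Sigma=X(\A_K^S)\cap\overline{T(K)}^S$.
\begin{enumerate}
\item If $P\in X(K)$ and $P^{-1}X$ is non-degenerate, then $P$ is an
isolated point of $\Sigma$.
\item If $X\cdot X^{-1}$ is non-degenerate, then $\Sigma$ is discrete.
\end{enumerate}
\end{thm}

If $\go_S^\times$ is infinite, the condition in (1) is also necessary. Since
there is no restriction on $\dim X$, the method can be applied to Weil
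restrictions, and this removes the hypothesis on the ground field. Put
$$c(d)=d+1+2d(2^d-d),\qquad\text{so that}\quad c(1)=4,\quad c(2)=11,\quad c(3)=34.$$

\begin{thm}{\rm (Theorem \ref{finite})}\label{main2}
Let $F$ be any number field and $X=\P^1_F\setminus D$. Suppose that $D$ has
at least $c(d)$ points over some finite extension $E$ of $F$, where
$d=[E:E\cap\Q^{\rm ab}]$. Then the right-hand side of \eqref{HV} is finite
for every $S$ and every model $\X$.
\end{thm}

The next statement should be compared with \cite{LX}, Corollary 3.10, which
concerns $\Q$ and imaginary quadratic fields and uses the full Brauer group.

\begin{thm}{\rm (Corollary \ref{open})}
Every point of a variety over a number field $F$ has an open neighborhood
$U$ such that $U(\A_F^S)^{B_S(U)}$ is discrete for all $S$.
\end{thm}

Finally we obtain the conjecture itself for curves with many punctures.

\begin{thm}{\rm (Theorem \ref{many})}\label{main4}
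For every number field $F$, every $S$ and every $A\ge1$ there is an integer
$m_0$ with the following property. If $D$ contains $m\ge m_0$ points of
$\P^1(F)$ of logarithmic height at most $(\log m)^A$, then \eqref{HV} holds
for the complement $\X$ of the closure of $D$ in $\P^1_{\go_S}$.
\end{thm}

We do not prove \eqref{HV} in general. Theorem \ref{main2} leaves room for
finitely many adelic points which are not global, and it does not cover
three punctures.

Let us describe the method. Suppose that an adelic solution $u$ close to $1$
is an $\ell$-th power for the primes $\ell<q$, but is not a $q$-th power. If
$q$ is the largest prime factor of $p-1$, then $u$ usually has order exactly
$q$ modulo $p$. On the other hand, a non-degenerate set acquires a point of
order $q$ modulo only $q^{O(1)}$ primes. This last remark goes back to the
work of Germain and Wendt on Fermat's equation; see \cite{CKSZ} for general
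varieties. That the obstruction should come from primes where the group of
points has smooth order is the idea of Poonen's heuristic \cite{Po}. To find
enough such primes we use two theorems from recent preprints of OpenAI, a
bilinear estimate \cite{O2} and a zero-free half-plane \cite{O3}. They are
stated below as Theorems \ref{typeII} and \ref{qrh} and are not reproved
here.

\section{Primes with smooth predecessor}\label{primes}

It is proved in \cite{O1} and \cite{O2} that $p-1$ is $p^\epsilon$-smooth
for many primes $p$. We need to prescribe in addition a divisor of $p-1$,
and to confine its largest prime factor to an arbitrary sparse set. The aim
of this section is the following statement.

\begin{prop}\label{smooth}
Fix an even integer $M\ge2$, an integer $k\ge 2$ and $B>0$. Let $Q$ be large
enough in terms of $M,k,B$, and put
$$x=Q^k,\qquad L=\log x,\qquad z=\exp(L^{0.1}).$$
Let $\cQ$ be a set of primes in $(Q,2Q]$ with
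$\sigma:=\sum_{q\in\cQ}1/q\ge(\log Q)^{-B}$. Then there are at least
$\sigma xL^{-2k}$ primes $p\in(x,2x]$ such that $p-1=Mqm$, where $q\in\cQ$
and all prime factors of $m$ lie in $[z,Q]$.
\end{prop}

\subsection{Two bilinear estimates}
The letters $\ell,p,q$ denote primes, and $\tau$ is the divisor function.
Put $W=\exp(L^{0.24})$ and $V=\prod_{\ell\le W}(1-1/\ell)$. An integer is
\emph{rough} if it has no prime factor $\le W$. Let $\rho$ be the
characteristic function of the rough integers. Given
$0.1<a_1<\dots<a_J<0.2$, let $\cP_i$ be the set of primes in
$[\exp(L^{a_i}),\exp(2L^{a_i})]$ and let
$V_i=\sum_{\ell\in\cP_i}1/\ell\sim\log2$. Let $\omega_i(h)$ be the number of
primes of $\cP_i$ dividing $h$. Put $\omega=\sum_i\omega_i$ and
$$\cW(h)=2^{J-\omega(h)}\prod_{i=1}^J\frac{\omega_i(h)}{V_i}.$$
This weight is bounded in terms of $J$.

\begin{thm}[\cite{O2}, Theorem 3.1]\label{typeII}
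Fix $\delta,C,C'>0$ and let $J$ be large enough in terms of them. Let
$H_1,H_2\ge x^\delta$ with $H_1H_2\asymp x$. Let $\Phi$ be a function with
$|\Phi|\le1$ and $\Phi(\ell h)=\Phi(h)$ for all $\ell\in\bigcup_i\cP_i$. Let
$\beta$ be supported on the rough integers of $[H_2,2H_2]$, with
$|\beta|\le L^C$. Then for every interval $I_1\subset[H_1,2H_1]$,
$$\sum_{m\in I_1}\sum_n\Big(1_{m\text{ \rm prime}}-\frac{\rho(m)}{V\log m}\Big)
\beta(n)\,\Phi(mn-1)\,\cW(mn-1)\ll xL^{-C'}.$$
\end{thm}

The second estimate is a special case of a theorem of Fouvry and
Radziwi\l\l. What matters for us is that the exponent $0.51$ exceeds $1/2$.

\begin{thm}[\cite{FR}, Corollary 1.1]\label{FR}
Let $H_1H_2\asymp x$ with $\exp(L^{0.09})\le H_2\le x^{0.001}$. Let $\alpha$
be a bounded sequence supported on $(H_1,2H_1]$, and let $\beta$ be the
characteristic function of the primes in a subinterval of $(H_2,2H_2]$. Then
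for every $C$,
$$\sum_{e\le x^{0.51}}\Big|\sum_{mn\equiv-1\ (e)}\alpha(m)\beta(n)
-\frac1{\varphi(e)}\sum_{(mn,e)=1}\alpha(m)\beta(n)\Big|\ll xL^{-C}.$$
\end{thm}

From now on $\Phi$ is the characteristic function of the integers $Mqm$,
where $q\in\cQ$ and all prime factors of $m$ lie in $[z,Q]$. It satisfies the
hypothesis of Theorem \ref{typeII} because $\cP_i\subset[z,Q]$. Put
$$a(n)=\Phi(n-1)\cW(n-1),\qquad \cA(I)=\sum_{n\in I}a(n),\qquad
\kappa=\prod_{\ell\le W,\ \ell\nmid M}\Big(1-\frac1{\ell-1}\Big).$$
Note that $\kappa\asymp V$. For an interval $I\subset(x,2x]$ of length
$|I|\ge1$, put
$$\bar a=\frac{\kappa\,\cA(I)}{V|I|}\ll1,\qquad f(n)=\rho(n)\,(a(n)-\bar a).$$

\begin{lem}\label{typeI}
For every fixed $J$ and $C$,
$$\sum_{e\le x^{0.505}}\rho(e)\tau(e)\Big|\sum_{n\in I,\ e\mid n}f(n)\Big|\ll xL^{-C}.$$
\end{lem}

\begin{proof}
Put $r(e)=\sum_{n\in I,\,e\mid n}a(n)-\cA(I)/\varphi(e)$. We first show that
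\begin{equation}\label{level}
\sum_{e\le x^{0.51},\ (e,M)=1}|r(e)|\ll xL^{-C}\quad\text{for every }C.
\end{equation}
By Cauchy's inequality and $\sum_{n\le2x}\tau(n)^2\ll xL^3$, a bounded change
of $a$ on $\theta x$ integers changes this sum by $O(\theta^{1/2}xL^2)$.
Unless $h$ is divisible by the square of a prime of $\cP_1$, which happens
for $O(x/z)$ values of $h$, we have
$$a(h+1)=\sum_{\ell m=h,\ \ell\in\cP_1}\Phi(m)\,
\frac{2^{J-1-\omega(m)}}{V_1}\prod_{i\ge2}\frac{\omega_i(m)}{V_i},$$
and in all cases the right-hand side lies between $0$ and $a(h+1)$. So we may
replace $a$ by this convolution. Cut the ranges of $\ell$ and $m$ into
intervals of relative length $\theta$, a large negative power of $L$. The
boxes which are only partly in the region $\ell m+1\in I$ involve
$O(\theta x)$ values of $h$ and can be dropped. Theorem \ref{FR} applies to
each of the $O(L\theta^{-2})$ remaining boxes. It remains to remove the
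condition $(h,e)=1$ from the main term. If $(e,M)=1$ and $\Phi(h)\ne0$, every
common prime factor of $e$ and $h$ is at least $z$. So the cost is
$\ll\sum_{\ell\ge z}(x/\ell)(L/\ell)\ll xL/z$. This proves \eqref{level}.

Let $e\le x^{0.505}$ be rough. The integers in the support of $a$ are prime
to $M$. Sift the multiples of $e$ in $I$ by the remaining primes up to $W$,
using the fundamental lemma (\cite{IK}, Chapter 6) with level $x^{0.005}$.
Since $e/\varphi(e)=1+O(L/W)$, we get, for every $C$,
$$\sum_{n\in I,\ e\mid n}\rho(n)a(n)=\frac{\kappa\,\cA(I)}e
+O\Big(\frac{xL^{-C}}e+\sum_t|r(et)|\Big),$$
where $t\le x^{0.005}$ is prime to $M$ and has no prime factor $>W$. The
products $et$ are all distinct. In the same way,
$\sum_{n\in I,\,e\mid n}\rho(n)=V|I|/e+O(xL^{-C}/e)$. Together with
\eqref{level}, this proves the lemma without the weight $\tau(e)$. The inner
sum in the lemma is $O(x/e)$, so the weight can be inserted by Cauchy's
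inequality.
\end{proof}

\subsection{Proof of Proposition \ref{smooth}}
Choose $\eta\asymp L^{-B-2k-10}$ with $1/\eta\in\Z$, and cut $(x,2x]$ into
intervals $I=(x',x'+\eta x]$. Put $\Delta=\rho\Lambda-\rho/V$, so that
$\Delta\ll L$ on $[1,2x]$. We claim that, if $J$ is large enough in terms of
$B$ and $k$, then
\begin{equation}\label{claim}
\sum_{n\in I}f(n)\Delta(n)\ll\eta^2xL^5 .
\end{equation}

Let $U=x^{0.005}$. Subscripts $\le U$ and $>U$ denote truncations. The
Dirichlet inverse of $\rho$ is $\rho\mu$, and $\rho\Lambda*\rho=\rho\log$.
This gives the following form of Vaughan's identity:
\begin{equation}\label{vaughan}
\Delta_{>U}=(\rho\mu)_{\le U}*\Big(\rho\log-\frac{\rho*\rho}V-\Delta_{\le U}*\rho\Big)
+\Delta_{>U}*\beta,
\end{equation}
where $\beta=\rho*(\rho\mu)_{>U}$.

At a rough integer $n\in I$, the first term of \eqref{vaughan} is equal to
$$\sum_{e\mid n,\ e\le U}\mu(e)\Big(\log\frac ne-\frac{\tau(n/e)}V\Big)
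-\sum_{ee'\mid n,\ e,e'\le U}\mu(e)\Delta(e').$$
Replace $\log n$ by $\log x'$, and replace $\tau(n/e)$ by twice the number of
divisors $j\le\sqrt{x'/e}$ of $n/e$. The second change omits the
factorizations $n/e=jj'$ in which both factors lie between $\sqrt{x'/e}$ and
$(1+\eta)\sqrt{x'/e}$. For a given $e$ there are $O(\eta^2x/e)$ of these.
Hence the two changes affect \eqref{claim} by $O(\eta^2xL^2)$. What is left
has the form $\sum_{e\mid n}c_e$, with $c_e\ll L\tau(e)$ independent of $n$
and $c_e=0$ for $e>x^{0.505}$. Its contribution is negligible by Lemma
\ref{typeI}.

The second term of \eqref{vaughan} contributes
$\sum\Delta(m)\beta(n)(a(mn)-\bar a)$, summed over $m,n>U$ with $mn\in I$.
Here $|\beta|\le\rho\tau$. We make four modifications.
\begin{enumerate}
\item Remove from $\Lambda$ the proper prime powers. The cost is
$O(xL^3U^{-1/2})$.
\item Remove the $n$ with $\tau(n)>\eta^{-2}$. The cost is
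$\ll\eta^2L\sum_{n\le 2x}\tau(n)^2x/n\ll\eta^2xL^5$.
\item Cut both ranges into intervals of relative length $\eta^2$, and drop
the boxes which are only partly in the region $mn\in I$. The cost is
$\ll L\sum_{n\le2x}\tau(n)\eta^2x/n\ll\eta^2xL^3$.
\item We now have
$\Delta(m)=(1_{m\text{ prime}}-\rho(m)/(V\log m))\log m$. Replace the last
factor by a constant on each box. The cost is $O(\eta^2xL^2)$.
\end{enumerate}
There remain $O(L\eta^{-4})$ boxes. On each of them, the terms with $a(mn)$
add up to $O(\eta^6x)$ by Theorem \ref{typeII}. This fixes the choice of $J$.
The terms with $\bar a$ satisfy the same bound, as one sees by summing first
over $m$ and using the prime number theorem and the fundamental lemma. This
proves \eqref{claim}.

By \eqref{claim} and the term $e=1$ of Lemma \ref{typeI}, we have
$\sum_{n\in I}f(n)\Lambda(n)\ll\eta^2xL^5$. Apply the prime number theorem
in $I$ and sum over the intervals. We obtain
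\begin{equation}\label{asymp}
\sum_{x<n\le2x}a(n)\rho(n)\Lambda(n)=\frac\kappa V\,\cA((x,2x])+O(\eta xL^5).
\end{equation}
To bound the main term from below, consider the integers
$$h=Mq\,\ell'_1\cdots\ell'_J\,\ell_1\cdots\ell_{2k-2},\qquad x<h+1\le2x,$$
with $q\in\cQ$, $\ell_i'\in\cP_i$ and
$\ell_1,\dots,\ell_{2k-3}\in(Q^{1/2},2Q^{1/2}]$. The last prime
$\ell_{2k-2}$ then ranges over a dyadic interval of size $Q^{1/2+o(1)}$. For
these $h$ we have $a(h+1)\gg1$, and each of them is obtained at most $(2k)!$
times. Hence $\cA((x,2x])\gg\sigma xL^{2-2k}$, which dominates the error in
\eqref{asymp}. As $a$ is bounded, its support contains
$\gg\sigma xL^{1-2k}$ primes of $(x,2x]$. The proposition follows. \qed

\section{Isolated adelic points on subvarieties of tori}\label{tori}

We shall use two classical facts about an arbitrary number field $F$. Let
$\Gamma=\go_S^\times$. By a theorem of Chevalley \cite{Ch} (see also
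\cite{LX}, Proposition 5.4), the closure of $\Gamma$ in
$\prod_{v\notin S}\go_v^\times$ is the profinite completion $\hG$. Thus
$\overline{F^\times}^S=F^\times\hG$, and $\hG$ is the open subgroup of
elements which are units at all $v\notin S$. Secondly, by \cite{Sc}, Theorem
2, for $\gamma\in F^\times$ and $N\ge1$,
\begin{equation}\label{schinzel}
\gamma\text{ is an $N$-th power in }F^{\rm ab}\ \Longrightarrow\
\gamma^{|\mu(F)|}\in F^{\times N}.
\end{equation}

In this section \emph{$K$ is a finite abelian extension of $\Q$}, $S$ is a
set of places of $K$ and $\Gamma=\go_S^\times$. Fix a multiple $M$ of $12$
such that $K\subset\Q(\mu_M)$ and every finite place of $S$ divides $M$. Then
$|\mu(K)|$ divides $M$. Put
$$N_y=M\prod_{\ell\le y}\ell .$$
For $u\in\hG^n$ and $v\notin S$, let $\bar u_v\in(k_v^\times)^n$ be the
reduction of $u$.

For the application in \S\ref{conj} we have to work in a family. Let $\Y$ be
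a constructible subset of $\G_m^n\times\mathbf A^r$ over $\go_K$. For
$b\in\go_K^r$, let $\Y_b\subset\G^n_{m,\go_K}$ be its fiber, and let $\|b\|$
be the maximum of $2$ and of the absolute values of the conjugates of the
coordinates of $b$. We say that $\Y_b$ is non-degenerate if its generic fiber
is. The main result of this section is the following.

\begin{thm}\label{gap}
Let $A\ge1$ be an integer. There is $y_0$, depending only on $K,S,M,\Y,A$,
such that the following holds for all $y\ge y_0$. Suppose that $\Y_b$ is
non-degenerate and $\log\|b\|\le y^A$. Let $u$ be an $N_y$-th power in
$\hG^n$ such that $\bar u_v\in\Y_b(k_v)$ for all but at most $y^A$ places
$v\notin S$. Then $u=1$.
\end{thm}

\subsection{Preliminary lemmas}
Fix finitely many polynomials $P_i$ over $\go_K$ such that, for a point with
values in a field, membership in $\Y$ depends only on which of the $P_i$
vanish. Part (1) of the next lemma is an argument of Mann \cite{Ma}.

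\begin{lem}\label{torsion}
There is $q_0$, depending only on $M$ and $\Y$, such that for every prime
$q>q_0$ and every non-degenerate $\Y_b$:
\begin{enumerate}
\item $\Y_b(\bar K)$ contains no point of order $q$;
\item the number of places $v$ such that $\Y_b(k_v)$ contains a point of
order $q$ is $O(q^{n+1}\log\|b\|)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\mathcal E\subset\Z^n$ be the set of exponents of the toric
variables occurring in the $P_i$. Take $q_0$ larger than $M$, than
$|\mathcal E|$, and than the order of the torsion subgroup of $\Z^n/R$ for
every subgroup $R$ generated by differences of elements of $\mathcal E$.
Suppose that $\zeta\in\Y_b(\bar K)$ has order $q$. Let $R$ be generated by
the $e-e'$ with $e,e'\in\mathcal E$ and $\zeta^e=\zeta^{e'}$. Then $\zeta$
lies in the identity component $H$ of the subgroup defined by $R$, so
$\dim H>0$. As $[K(\mu_q):K]=q-1$, every proper subset of $\mu_q$ is linearly
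independent over $K$. Hence, if $P_i(\zeta,b)=0$, the coefficients of
$P_i(\cdot,b)$ add up to zero in each class modulo $R$, and $P_i(\cdot,b)$
vanishes on $H$. The other $P_i(\cdot,b)$ do not vanish identically on $H$.
So the generic point of $H$ lies in $\Y_b$, a contradiction.

(2) A point of order $q$ in $\Y_b(k_v)$ is the reduction of a point
$\zeta\in\mu_q^n$ of order $q$ at a prime of $K(\mu_q)$ above $v$. By (1),
this prime divides one of the non-zero algebraic integers $P_i(\zeta,b)$.
There are $O(q^n)$ of these, and their absolute norms are at most
$\|b\|^{O(q)}$.
\end{proof}

\begin{thm}[\cite{O3}, Theorem 1.2]\label{qrh}
The $L$-function of a Hecke character of finite order of a cyclotomic field
containing $\mu_{12}$ has no zero in the half-plane
${\rm Re}(s)>1-10^{-6}$.
\end{thm}

We use it in the way Hooley \cite{Ho} used the Riemann hypothesis; compare
\cite{O3}, Proposition 2.2.

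\begin{lem}\label{split}
Let $q\le x$ be a prime not dividing $M$ and let
$\gamma\in\Gamma\setminus\Gamma^q$. The number of primes $p\le2x$ with
$p\equiv1\pmod{Mq}$, such that $\gamma$ is a $q$-th power in $k_v$ for some
$v\mid p$, is $O(xq^{-2}+x^{1-10^{-7}})$. The constant depends only on $M$.
\end{lem}

\begin{proof}
Such a place $v$ splits completely in $E=\Q(\mu_{Mq},\gamma^{1/q})$. By
\eqref{schinzel}, $[E:K]\ge q(q-1)$. As $E$ is unramified outside $Mq$, its
discriminant satisfies $\log|d_E|\ll[E:\Q]\log q$. The zeta function of $E$
is a product of Hecke $L$-functions of $\Q(\mu_{Mq})$, to which Theorem
\ref{qrh} applies. By the explicit formula (see for instance \cite{FSW}), the
number of primes of $E$ of norm at most $2x$ is
$$\ll x+x^{1-10^{-6}}(\log x)\big(\log|d_E|+[E:\Q]\log x\big).$$
Now divide by $[E:K]$.
\end{proof}

\subsection{Proof of Theorem \ref{gap}}
Put $k=n+A+2\cdot10^7$ and $B=20k+11$. Let $\cQ$ be the set of primes $q$
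such that $u$ is not a $q$-th power in $\hG^n$. It contains no prime $\le y$.
Let $\sigma(Q)$ be the sum of $1/q$ over $q\in\cQ\cap(Q,2Q]$.

\medskip\noindent\emph{Step 1. If $y_0$ is large, then
$\sigma(Q)<(\log Q)^{-B}$ for $Q=y,2y,4y,\dots$}

Suppose not, and let $Q$ be the first value for which this fails. Let $x,L,z$
be as in Proposition \ref{smooth}. By the minimality of $Q$,
$$\sum_{\ell\in\cQ,\ z\le\ell\le Q}\frac1\ell\ll(\log z)^{1-B}=L^{-2k-1}.$$
Proposition \ref{smooth} provides $\sigma(Q)xL^{-2k}$ primes $p=Mqm+1$ in
$(x,2x]$, with $q\in\cQ\cap(Q,2Q]$ and all prime factors of $m$ in $[z,Q]$.
For a given $q$ we have $m\le x/q$. So the number of such $m$ which are not
squarefree, or which have a prime factor in $\cQ$, is $O(xL^{-2k-1}/q)$.
After discarding these, at least half of our primes remain. Hence some $q$
belongs to at least
\begin{equation}\label{lower}
\frac{xL^{-2k}}{2q}\ge\frac14\,Q^{k-1}L^{-2k}
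\end{equation}
of the remaining primes. For each of them choose a place $v\mid p$ of $K$.
Then $k_v=\mathbb F_p$. Moreover $u$ is an $Mm$-th power, so $\bar u_v^q=1$.
There are three possibilities.
\begin{enumerate}
\item $\bar u_v\notin\Y_b(k_v)$. This happens at most $y^A\le Q^A$ times.
\item $\bar u_v$ lies in $\Y_b(k_v)$ and has order $q$. By Lemma
\ref{torsion}, this happens $O(Q^{n+1+A})$ times.
\item $\bar u_v=1$. Some coordinate of $u$ is congruent modulo $q$-th powers
to an element $\gamma\in\Gamma\setminus\Gamma^q$, and $\gamma$ is then a
$q$-th power in $k_v$. By Lemma \ref{split}, this happens $O(Q^{k-2})$ times.
\end{enumerate}
The total is $O(Q^{k-2})$, with a constant independent of $u$, $b$ and $y$.
This contradicts \eqref{lower} when $y_0$ is large.

\medskip\noindent\emph{Step 2. We have $u=1$.}

Being an $M$-th power, $u$ has its coordinates in a closed torsion-free
subgroup of $\hG$. Suppose that the pro-$q$ component $u_{(q)}$ of $u$ is
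non-trivial for some prime $q$. Then $R=\{e\in\Z^n:u_{(q)}^e=1\}$ is a proper
saturated subgroup of $\Z^n$. It defines a subtorus $H$ of positive
dimension. We shall show that $\Y_b(\bar K)\cap H(\bar K)$ is Zariski dense in
$H$, contrary to the hypothesis.

Let $j>v_q(M)$ and $N=\lcm(M^2,q^{2j})$. Choose $\gamma\in\Gamma^n$ congruent
to $u$ modulo $q^j$-th powers, and put $E=\Q(\mu_N,\gamma^{1/q^j})$. This is
a Galois extension of $K$. Consider the Kummer homomorphism
$$\zeta:\Gal(E/K(\mu_{q^j}))\to\mu_{q^j}^n,\qquad
\zeta(g)=g(\gamma^{1/q^j})/\gamma^{1/q^j}.$$
If $e\in R$, then $\gamma^e\in\Gamma^{q^j}$. Hence $\zeta$ takes its values
in $H$. Let $G_j$ be the image of $\Gal(E/\Q(\mu_N))$. Define
$c\in(\Z/N)^\times$ by $c\equiv1+q^j\pmod{q^{2j}}$ and by $c\equiv1+M$ modulo
the prime-to-$q$ part of $M^2$. It fixes $K(\mu_{q^j})$. The values
$\zeta(g)$, for $g$ acting on $\mu_N$ by $c$, form a coset $C_j$ of $G_j$.

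We claim that $C_j\subset\Y_b(\bar K)$. Fix such a $g$. For a prime
$\ell\nmid Mq$, put $\ell^*=\ell$ if $\ell\in\cQ$ and $\ell^*=\ell^2$
otherwise. By Step 1,
\begin{equation}\label{tail}
\sum_{\ell^*>t}1/\ell^*\ll(\log t)^{1-B}.
\end{equation}
Consider the places $v$ of $K$ of degree one, say above $p$, which are
unramified in $E$ with Frobenius conjugate to $g$. The field $E$ is
unramified outside $Mq$, so $E$ and the fields $\Q(\mu_{\ell^*})$ are
linearly disjoint over $\Q$. By Chebotarev's theorem and \eqref{tail}, the
places for which $\ell^*\nmid p-1$ for all $\ell^*\le t$ have a density
bounded below independently of $t$. On the other hand, the number of primes
$p\le Z$ with $\ell^*\mid p-1$ for some $\ell^*>t$ is
$$\ll\frac Z{\log Z}(\log t)^{1-B}+Z(\log Z)^{1-B},$$
by the Brun-Titchmarsh inequality for $\ell^*\le\sqrt Z$ and the trivial
bound otherwise. Taking $t$ large, we find infinitely many such places $v$
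for which no $\ell^*$ divides $p-1$.

For these places $p\equiv c\pmod N$. So the integer $s=(p-1)/q^j$ is
congruent to $1$ modulo $q^j$, and $u$ is an $s$-th power. It follows that
$\bar u_v^{q^j}=1$ and
$$\bar u_v=\bar u_v^{\,s}=\bar\gamma_v^{\,s}.$$
The last element is the reduction of $\zeta(g)$ at a prime of $E$ above $v$.
Thus $\zeta(g)$ reduces into $\Y_b$ at infinitely many primes. Almost all
primes divide none of the non-zero $P_i(\zeta(g),b)$, so
$\zeta(g)\in\Y_b(\bar K)$. This proves the claim.

Finally let $e\in\Z^n\setminus R$. If the character $e$ is trivial on $G_j$,
then $\gamma^e$ is a $q^j$-th power in $\Q(\mu_N)$. By \eqref{schinzel},
$u^{Me}$ is then a $q^j$-th power in $\hG$, which is false for large $j$.
Consequently, finitely many distinct characters of $H$ remain distinct on
$G_j$ for large $j$, and they are then linearly independent on $C_j$. So no
non-zero regular function on $H$ vanishes on all the $C_j$. This proves the
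required density, and the theorem. \qed

\begin{cor}\label{isolated}
Let $X$ be a closed subvariety of $T=\G^n_{m,K}$ and put
$\Sigma=X(\A_K^S)\cap\overline{T(K)}^S$.
\begin{enumerate}
\item If $P\in X(K)$ and $P^{-1}X$ is non-degenerate, then $P$ is an
isolated point of $\Sigma$.
\item If the image $X\cdot X^{-1}$ of the quotient map $X\times X\to T$ is
non-degenerate, then $\Sigma$ is discrete.
\end{enumerate}
\end{cor}

\begin{proof}
The $N_y$-th powers in $\hG^n$ form an open subgroup of $\overline{T(K)}^S$.
Let $P\in\Sigma$, and let $u$ be an element of this subgroup with
$Pu\in\Sigma$. In case (1), let $\Y$ be the closure of $P^{-1}X$ in
$\G^n_{m,\go_K}$. In case (2), let $\Y=\X\cdot\X^{-1}$, where $\X$ is the
closure of $X$. In both cases $\bar u_v\in\Y(k_v)$ at all places $v\notin S$
where $P$ is integral. Theorem \ref{gap}, with $r=0$, gives $u=1$ when $y$ is
large in terms of $P$.
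\end{proof}

\section{Brauer-Manin sets of rational curves}\label{curves}

Now $F$ is an arbitrary number field. We pass to an abelian subfield by
taking norms. Let us start with two standard lemmas.

\begin{lem}\label{closure}
Let $X$ be a variety over $F$, let $E/F$ be a finite extension and let $S_E$
be the set of places above $S$. If $f$ is an invertible function on $X_E$ and
$x\in X(\A_F^S)^{B_S(X)}$, then $f(x)\in\overline{E^\times}^{S_E}$.
\end{lem}

\begin{proof}
The quotient of $(\A_E^{S_E})^\times$ by $\overline{E^\times}^{S_E}$ is
profinite. By class field theory, its characters are the
$\chi\in H^1(E,\Q/\Z)$ which vanish locally at $S_E$. The corestriction to
$X$ of the cyclic algebra $(\chi,f)$ lies in $B_S(X)$, and its pairing with
$x$ is $\chi(f(x))$.
\end{proof}

\begin{lem}\label{separate}
Let $w_1,\dots,w_k\in\overline{F^\times}^S$ be different from $1$. Then there
are infinitely many places at which all of them are different from $1$.
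\end{lem}

\begin{proof}
Let $\Gamma=\go_S^\times$. The $w_i$ lie in $\go_{S'}^\times\hG$ for some
$S'\supset S$. As $\go_{S'}^\times/\Gamma$ is free, this group embeds in the
profinite completion of $\go_{S'}^\times$. So we may assume that $w_i\in\hG$.
Those of finite order are roots of unity of $F$ and can be ignored. Choose
$N$ such that the others have order $>k|\mu(F)|$ in $\Gamma/\Gamma^N$, and
represent them by $\gamma_i\in\Gamma$. By \eqref{schinzel}, each field
$F(\mu_N,\gamma_i^{1/N})$ has degree $>k$ over $F(\mu_N)$. By Chebotarev's
theorem, infinitely many primes of $F(\mu_N)$ split completely in none of
these fields. At such a prime no $w_i$ is an $N$-th power.
\end{proof}

Let $K$ be a subfield of $F$, abelian over $\Q$, and let $d=[F:K]$. Let $I$
be a finite subset of $\P^1(F)$ with $|I|\ge2$. For each $i\in I$ choose a
non-zero linear form $\lambda_i$ over $F$ vanishing at $i$. These forms
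define a closed immersion of $X_I=\P^1_F\setminus I$ into the split torus
$T_I=\G_m^I/\G_m$. Put
$$\Sigma_I=X_I(\A_F^S)\cap\overline{T_I(F)}^S,\qquad R_I=\Res_{F/K}X_I,$$
and consider the morphism over $K$
$$\nu_I:R_I\to T_I,\qquad x\mapsto(N_{F/K}\lambda_i(x))_{i\in I}.$$
Let $Y_I\subset T_I$ be the image of $R_I\times R_I$ under
$(x,x')\mapsto\nu_I(x')/\nu_I(x)$. It is important here that we take the
image and not its closure.

\begin{prop}\label{select}
{\rm (1)} If $|I|>d$, then $\nu_I$ is quasi-finite.

{\rm (2)} Let $I_0$ consist either of $c(d)$ points of $\P^1(F)$ or of $3d+1$
points of $\P^1(K)$. Then there is $I\subset I_0$ with $|I|>d$ such that
$Y_I$ is non-degenerate.
\end{prop}

\begin{proof}
Over $\bar K$, a point of $R_I$ is given by non-zero vectors
$\xi=(\xi_\sigma)_\sigma$, indexed by the $K$-embeddings $\sigma$ of $F$. The
coordinates of $\nu_I$ are the multilinear forms
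$$G_i(\xi)=\prod_\sigma\lambda_i^\sigma(\xi_\sigma).$$
Suppose that the $\xi_\sigma$ have coordinates in the function field of a
smooth projective curve $C$ over $\bar K$. Fix a point of $C$, and scale each
$\xi_\sigma$ to be regular and non-zero there. For each $\sigma$, at most one
$\lambda_i^\sigma(\xi_\sigma)$ vanishes at this point. Hence at most $d$ of
the functions $G_i(\xi)$ vanish there.

(1) Suppose that a fiber of $\nu_I$ contains a curve, and let $C$ be its
smooth projective model. Some $\xi_\sigma:C\to\P^1$ is non-constant, hence
surjective. So some $G_i(\xi)$ vanishes at a point of $C$. As their ratios
are constant, all the $G_i(\xi)$ vanish there. Thus $|I|\le d$.

(2) Let $r(I)$ be the dimension of the span of the $G_i$, $i\in I$. Then
$r(I)\le2^d$. If $I\subset\P^1(K)$ the $G_i$ are symmetric, so $r(I)\le d+1$.
Any $d+1$ of the $G_i$ are linearly independent, because one can choose $\xi$
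at which $d$ prescribed ones vanish and no other does. Hence $I_0$ satisfies
\begin{equation}\label{prop}
r(I)\ge d+1,\qquad |I|\ge d+1+2d\,(r(I)-d).
\end{equation}
Let $I$ be a minimal subset of $I_0$ satisfying \eqref{prop}. Then
$|I|\ge3d+1$.

Suppose that $Y_I$ is degenerate. Then it contains the generic point of a
subtorus of dimension one, say $t\mapsto(t^{k_i})_i$, with the $k_i$ not all
equal. So there are a curve $C$, functions $t,g\in\bar K(C)^\times$ with $t$
non-constant, and points $\xi,\xi'$ of $R_I$ over $\bar K(C)$, such that
$$G_i(\xi')=g\,t^{k_i}G_i(\xi)\ne0\qquad\text{for all }i\in I.$$
Compare the orders at a zero of $t$. We see that the $k_i$ have a common
value $k$, with at most $2d$ exceptions. Let $I'=\{i\in I:k_i=k\}$. The
$\bar K$-linear map $G\mapsto G(\xi')-g\,t^kG(\xi)$ kills $G_i$ if and only if
$i\in I'$. Since $I'\ne I$, we get $r(I')<r(I)$. As $|I'|\ge|I|-2d\ge d+1$,
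the set $I'$ also satisfies \eqref{prop}. This contradicts the minimality of
$I$.
\end{proof}

\begin{prop}\label{discrete}
If $|I|>d$ and $Y_I$ is non-degenerate, then $\Sigma_I$ is discrete for
every $S$.
\end{prop}

\begin{proof}
Identify $T_I$ with $\G_m^n$, where $n=|I|-1$. Let $S_0$ be the set of places
of $K$ below $S$, and let $\Gamma_F=\go_S^\times$ and
$\Gamma=\go_{S_0}^\times$. The local norms induce a continuous homomorphism
$N:\hG_F^n\to\hG^n$. Extend $\nu_I$ to a morphism of schemes of finite type
over $\go_K$, and let $\Y$ be the corresponding constructible set with
generic fiber $Y_I$.

Fix $x\in\Sigma_I$. The points $x'=xw$ of $\Sigma_I$, with $w$ an $N_y$-th
power in $\hG_F^n$, form a neighborhood $\Omega$ of $x$. Since $X_I$ is
closed in $T_I$, all points of $\Omega$ are integral outside a finite set of
places which does not depend on $y$. Outside a finite set of places $v$ of
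$K$, again independent of $y$ and $w$, we therefore have
$N(w)_v=\nu_I(x'_v)/\nu_I(x_v)$, and this element reduces into $\Y$. Here
$x_v$ and $x'_v$ are viewed in $R_I(K_v)$. By Theorem \ref{gap}, $N(w)=1$ if
$y$ is large.

Let $\delta$ bound the cardinality of the geometric fibers of $\nu_I$. By
what precedes, $\Omega$ has at most $\delta$ distinct components at almost
every place of $F$. By Lemma \ref{separate}, any finite set of distinct
points of $\Sigma_I$ remains distinct at infinitely many places. Hence
$|\Omega|\le\delta$, and $x$ is isolated.
\end{proof}

\begin{thm}\label{finite}
Let $X=\P^1_F\setminus D$. Let $E$ be a finite extension of $F$, and put
$K=E\cap\Q^{\rm ab}$ and $d=[E:K]$. Suppose that $D(E)$ contains $c(d)$
points, or that it contains $3d+1$ points of $\P^1(K)$. Then
$X(\A_F^S)^{B_S(X)}$ is discrete for every $S$, and
$(\prod_{v\notin S}\X(\go_v))^{B_S(X)}$ is finite for every model $\X$ of $X$
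over $\go_S$.
\end{thm}

\begin{proof}
Choose $I\subset D(E)$ by Proposition \ref{select}, applied to $E/K$. By
Lemma \ref{closure}, there is a continuous injection of $X(\A_F^S)^{B_S(X)}$
into the set $\Sigma_I$ formed with $E$ and $S_E$. The latter is discrete by
Proposition \ref{discrete}. The second set in the statement is a compact
subset of the first.
\end{proof}

\begin{example}
Let $F=\Q$ and let $D$ be defined by a binary form of degree at least $4$,
without multiple factors, whose splitting field is abelian. Then $d=1$, and
the theorem applies to the associated Thue-Mahler equations for all $S$. The
form may be irreducible, for instance $(x^5-y^5)/(x-y)$. This is the case of
a single closed point, which is excluded in \cite{LX}, Corollary 5.11.
\end{example}

\begin{cor}\label{open}
Every point of a variety over $F$ has an open neighborhood $U$ such that
$U(\A_F^S)^{B_S(U)}$ is discrete for all $S$.
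\end{cor}

\begin{proof}
We may assume that the variety is closed in $\mathbf A^r_F$. Choose a set $D$
of $3[F:\Q]+1$ rational numbers, none of which is a coordinate of the given
point, and put $X=\P^1_F\setminus D$. Then a neighborhood $U$ of the point is
a subvariety of $X^r$. By functoriality, $U(\A_F^S)^{B_S(U)}$ injects
continuously into the $r$-th power of the discrete set $X(\A_F^S)^{B_S(X)}$.
\end{proof}

\section{Harari-Voloch's conjecture for curves with many punctures}\label{conj}

So far Theorem \ref{gap} has been applied to the quotient of two nearby
points. When there are many punctures, the pigeonhole principle allows us to
apply it to a single adelic point. This is where the uniformity in $b$ is
needed.

\begin{thm}\label{many}
Let $F$ be a number field, let $S$ be as above and let $A\ge1$. There is
$m_0=m_0(F,S,A)$ with the following property. Let $D$ be a reduced divisor on
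$\P^1_F$ which contains $m\ge m_0$ points of $\P^1(F)$ of logarithmic height
at most $(\log m)^A$. Let $X=\P^1_F\setminus D$, and let $\X$ be the
complement of the closure of $D$ in $\P^1_{\go_S}$. Then
$$\X(\go_S)=\Big(\prod_{v\notin S}\X(\go_v)\Big)^{B_S(X)}.$$
\end{thm}

\begin{proof}
We may assume that $A$ is an integer. We use the notation of \S\ref{curves}
with $K=\Q$ and $d=[F:\Q]$. Fix a basis of $\go_F$ over $\Z$, and integral
ideals representing the ideal classes of $F$. Let $S_0$ consist of the places
of $\Q$ which lie below $S$ or divide the norm of one of these ideals. Let
$S'$ be the set of places of $F$ above $S_0$, let $s=|S_0|$, and let $\Gamma$
be the group of $S_0$-units of $\Q$. It has $s$ generators.

For each of the $m$ given points, choose the form $\lambda_i$ so that its
coefficients generate one of the fixed ideals. By Dirichlet's unit theorem,
we can multiply $\lambda_i$ by a unit so that the coordinates of its
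coefficients are at most $\exp(O((\log m)^A))$ in absolute value.

Let $x$ belong to the right-hand side. For $v\notin S'$, write $x_v$ in
coprime homogeneous coordinates. Then all the $\lambda_i(x_v)$ are units. By
Lemma \ref{closure}, the projection of $(\lambda_i/\lambda_1)(x)$ to
$\A_F^{S'}$ lies in the closure of $\go_{S'}^\times$. Let $u_i\in\hG$ be its
norm.

Put $y=(\log m)/(4s)$. Since $N_y\le M4^y$, the group $\hG/\hG^{N_y}$ has at
most $M^s\sqrt m$ elements. So, if $m$ is large, there are $c(d)$ indices $i$
for which the $u_i$ have the same class in this group. Among them choose a
set $I$ as in Proposition \ref{select}(2). Identify $T_I$ with $\G_m^n$ by
dividing by one of the coordinates. Then $(u_i)_{i\in I}$ defines an $N_y$-th
power $u$ in $\hG^n$, and $u_p=\nu_I(x_p)$ for all $p\notin S_0$.

Consider the scheme over $\Z$ of pairs $(\xi,b)$, where $\xi$ is a point of
$\Res_{\go_F/\Z}\mathbf A^2$ and $b\in\mathbf A^{2d(n+1)}$ is the list of
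coordinates of $n+1$ linear forms whose values at $\xi$ have invertible
norms. Let $\Y$ be its image in $\G_m^n\times\mathbf A^{2d(n+1)}$ under the
map given by the ratios of these norms and by $b$. This is a constructible
set. It depends only on $F$ and on $n<c(d)$. Let $b$ be the list attached to
$(\lambda_i)_{i\in I}$. Then $\bar u_p\in\Y_b(\mathbb F_p)$ for all
$p\notin S_0$. The generic fiber of $\Y_b$ is $\nu_I(R_I)$. If it contained a
dense open subset of a subtorus $H$, then $Y_I$ would contain $H$. So $\Y_b$
is non-degenerate. Finally, $\log\|b\|\le y^{A+1}$ for large $m$. Hence
Theorem \ref{gap} gives $u=1$, provided that $m_0$ is large in terms of
$F,S,A$.

Thus $x_p$ lies on the finite scheme $\nu_I^{-1}(1)$ for every $p\notin S_0$.
Let $Z\subset X_I$ be the image of $\nu_I^{-1}(1)_F$ under the canonical
projection $(R_I)_F\to X_I$. It is finite, and $x_v\in Z(F_v)$ for all
$v\notin S'$. By \cite{LX}, Theorem 5.7, for a finite subscheme $Z$ of a
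torus one has
$$\overline{T_I(F)}^{S'}\cap Z(\A_F^{S'})=Z(F).$$
So there is $P\in X_I(F)$ with $x_v=P$ for all $v\notin S'$. By Lemma
\ref{separate}, applied to the coordinates of $xP^{-1}$, the same equality
holds for all $v\notin S$. Therefore $P\in\X(\go_S)$ and $x=P$. The opposite
inclusion is the reciprocity law.
\end{proof}

\begin{example}
Fix $F$ and $S$. Let $a_1,\dots,a_m$ be distinct non-zero integers with
$|a_i|\le m^{\log m}$, and let $D=\{1/a_1,\dots,1/a_m\}$. The model $\X$
contains the section $0$, so there is no local obstruction. The theorem shows
that \eqref{HV} holds for $\X$ once $m$ is large.
\end{example}

\begin{rem}
In \S\ref{tori}, the hypothesis that $K$ is abelian is what allows the
congruence $p\equiv1\pmod M$ to force $k_v=\mathbb F_p$. We do not know how
to prove Proposition \ref{smooth} for the primes which split in a non-abelian
field. This is the reason why the number of punctures in Theorem \ref{finite}
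grows with $d$.
\end{rem}

\end{document}
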